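# Local systems on the punctured disk as a factorization centralizer

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a reductive group. We show that module categories for quasicoherent sheaves on the moduli of de Rham $G$-local systems on the punctured disk embed fully faithfully into factorization module categories for $\mathsf{Rep}(G)$. There is no restriction on the ramification or on how it varies. This proves a conjecture in local geometric Langlands that was previously known for local systems with restricted variation.

**Contents**

1. Introduction
2. Preliminaries on factorization
3. Connections with bounded poles
4. An approximation theorem for the vacuum module
5. Factorization functors at a geometric point
6. Proof of the main theorem

## 1. Introduction

### 1.1. What do we prove?

Let $\mathrm{LS}$ be the moduli space of de Rham $G$-local systems on the punctured disk around a point $x$ of a curve. A DG category can lie over $\mathrm{LS}$ in two senses:

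- It can carry an action of $\mathsf{QCoh}(\mathrm{LS})$. This is the structure predicted by local geometric Langlands.
- It can be a factorization module at $x$ for $\mathsf{Rep}(G)$. This is the structure supplied by geometric Satake.

The first structure induces the second through a functor
$$\Phi:\mathsf{QCoh}(\mathrm{LS})\text{-}\mathsf{mod}\longrightarrow \mathsf{Rep}(G)\text{-}\mathsf{mod}^{\mathrm{fact}}_x,$$
recalled in §2.1, which does not change the underlying DG category.

**Theorem 1.1.1.** *Let $G$ be connected reductive. Then $\Phi$ is fully faithful. That is, for any $\mathsf{QCoh}(\mathrm{LS})$-module categories $\mathcal M_1,\mathcal M_2$, the functor*
$$\mathrm{Fun}_{\mathsf{QCoh}(\mathrm{LS})}(\mathcal M_1,\mathcal M_2)\longrightarrow \mathrm{Fun}^{\mathrm{fact}}(\Phi\mathcal M_1,\Phi\mathcal M_2)$$
*is an equivalence.*

This statement is recorded as Conjecture 1 in [Bo]. Raskin proved it for categories supported on the formal neighborhood of the trivial local system ([R2] Theorem 9.13.1). That case is an input to the factorizable derived Satake theorem of Campbell–Raskin [CR].

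The strongest earlier result known to us is Bogdanova's [Bo]. It treats local systems with restricted variation, whose semisimplification is not allowed to move. There is also an automorphic counterpart, due to Chen–Fu–Gaitsgory–Yang [CFGY]. For a torus, that theorem and ours correspond under local class field theory.

### 1.2. Applications

Taking both modules to be free gives the description in the title.

**Corollary 1.2.1.** *The monoidal category $\mathsf{QCoh}(\mathrm{LS})$ is the category of all endofunctors of the factorization $\mathsf{Rep}(G)$-module $\mathsf{QCoh}(\mathrm{LS})$.*

Next, a category acted on by the loop group of the Langlands dual of $G$ is functorially a factorization $\mathsf{Rep}(G)$-module (see the introduction to [Bo]). A *spectral decomposition* is a lift of this structure along $\Phi$. By Theorem 1.1.1, a spectral decomposition is unique up to contractible choice if it exists. Moreover, any equivariant functor between categories that admit one is canonically $\mathsf{QCoh}(\mathrm{LS})$-linear. We do not study the essential image of $\Phi$.

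### 1.3. The topological heuristic

In topology, $\mathbb E_2$-modules for $\mathsf{Rep}(G)$ are modules for its Hochschild homology $\mathsf{QCoh}(G/G)$. So the Betti analogue of the theorem is formal.

The de Rham moduli space is not an algebraic stack. For example, at $a=j\in\mathbb Z$ the $GL_2$-connection $d+\mathrm{diag}(a,0)\,dt/t$ has an automorphism with a pole of order $|j|$. Thus isomorphisms between two families of connections form only an ind-scheme, although its geometric fibers are schemes. Bogdanova's theorem controls those fibers. But a functor can be an equivalence on every fiber without being an equivalence, so we need a finiteness statement that holds uniformly in families.

### 1.4. Centralizers and the vacuum module

Our method comes from [CR]. Following Gaitsgory and Lurie, that paper describes a centralizer as factorization modules for the kernel of the identity functor. It then shows that the vacuum module is almost compact in families, which allows an equivalence to be tested at a point of the curve.

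We apply these ideas to a nonconstant factorization category, built from connections with a pole of order at most $r$ at $x$. It equals $\mathsf{Rep}(G)$ away from $x$, and its fiber at $x$ is $\mathsf{QCoh}(Y)$, where $Y=t^{-r}\mathfrak g[[t]]dt/\mathfrak L^+G$. The points at which we test are now points of $Y$.

Pullback along $\pi:Y\to \mathrm{LS}$ has a left adjoint $\pi_?$, and the main task is to compute maps from the vacuum module to $\pi^*\pi_?$. We approximate the vacuum by compact objects in Theorem 4.6.1, and we bound the amplitude of $\pi_?$ uniformly in Proposition 3.5.1. Together with Bogdanova's theorem, these results show that the error terms form the zero pro-object. This vanishing survives tensoring with any module category, including one with no t-structure.

Some of the tools have precedents. Vanishing of pro-objects is used in the same way in Mathew's descendability [Mat] and Raskin's effective monads [R3]. Bounded-below factorization modules for commutative algebras are described in [ABC+], extending [BD]. The dimension bound in §3.5 goes back to Frenkel–Zhu [FZ].

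### 1.5. Notation and conventions

The ground field $k$ is algebraically closed of characteristic zero. We fix a smooth connected affine curve $X$, a point $x\in X(k)$, and a formal coordinate $t$ at $x$. The group $G$ is connected reductive of dimension $d$.

We work in derived algebraic geometry. Quotients are étale sheafified, which does not affect $\mathsf{QCoh}$. The affine Grassmannian $\mathrm{Gr}=\mathfrak LG/\mathfrak L^+G$ is classical ([GR] §9.3), and we write it as a union of projective schemes $\mathrm{Gr}_n$. A *geometric point* is a map from $\operatorname{Spec}\kappa$, with $\kappa\supset k$ algebraically closed.

DG categories are presentable and functors between them are continuous. The symbol $\mathrm{Hom}$ denotes a complex, and degrees are cohomological. "Generate" refers to colimits and shifts. For factorization we use the conventions of [R1] and [CR] §3.

## 2. Preliminaries on factorization

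This section recalls the functor $\Phi$ and fixes notation. Nothing in it is new.

### 2.1. Modules attached to local systems

Put
$$\mathrm{LS}=\mathfrak g((t))dt/\mathfrak LG,\qquad \mathcal A=\mathsf{QCoh}(\mathrm{LS}).$$
For a finite set $I$, let $\mathrm{LS}_I\to X^I_{\mathrm{dR}}$ classify connection forms on $D_{\underline x\cup x}\setminus x$ modulo gauge transformations. Here $D_{\underline x\cup x}$ is the formal disk around $x$ and the points $\underline x$.

Restriction to smaller disks gives maps $\mathrm{LS}_I\to\mathrm{LS}_J$ for $J\subset I$, and in particular $\mathrm{LS}_I\to \mathrm{LS}$. Over the disjoint locus, $\mathrm{LS}_{I\sqcup J}$ is the product of $\mathrm{LS}_J$ with the moduli of local systems on the unpunctured disk $D_{\underline x}$. Quasicoherent sheaves on the latter form the factorization category $\mathsf{Rep}(G)$ ([R2] Lemma 9.8.1).

Hence for any prestack $T\to\mathrm{LS}$, the categories
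$$\mathbf Q(T)_I=\mathsf{QCoh}(T\times_{\mathrm{LS}}\mathrm{LS}_I)$$
form a unital factorization $\mathsf{Rep}(G)$-module $\mathbf Q(T)$ at $x$. It has a commuting action of $\mathsf{QCoh}(T)$. If $T'\to T$ is affine, then
$$\mathbf Q(T')=\mathbf Q(T)\otimes_{\mathsf{QCoh}(T)}\mathsf{QCoh}(T').\tag{2.1.1}$$
By definition, $\Phi(\mathcal M)=\mathbf Q(\mathrm{LS})\otimes_{\mathcal A}\mathcal M$.

### 2.2. Factorization functors

We write $\mathrm{Fun}^{\mathrm{fact}}$ for the DG category of morphisms of factorization $\mathsf{Rep}(G)$-modules. For such a morphism $H$, let $H_x$ be the underlying functor.

Stratify $X^I$ according to which coordinates equal $x$. On each stratum, $H$ is $\mathrm{id}\otimes H_x$. It follows that $H\mapsto H_x$ is conservative. For the same reason, lax unital morphisms of modules are strictly unital.

## 3. Connections with bounded poles

This section contains the geometry that we need. Proposition 3.3.2 allows us to argue fiberwise on a stack of infinite type, and Proposition 3.5.1 is the uniform bound mentioned above.

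### 3.1. Known finiteness results

Fix $r\ge1$, and put
$$S=t^{-r}\mathfrak g[[t]]dt,\qquad Y=S/\mathfrak L^+G,\qquad \mathcal R=\mathsf{QCoh}(Y).$$
Denote the projections by $S\xrightarrow{q}Y\xrightarrow{\pi}\mathrm{LS}$. We add a subscript $r$ when it varies. The stack $Y$ has affine diagonal. A finite-dimensional representation $V$ of $G$ defines a vector bundle on $Y$, also denoted $V$.

**Theorem 3.1.1** (Raskin, [R3] §§2–3).

(a) *The functor $\Gamma(Y,-)$ has finite cohomological dimension.*

(b) *Let $K_m\subset\mathfrak L^+G$ denote the $m$-th congruence subgroup. For some $m\geq 1$, all geometric fibers of*
$$Y':=S/K_m\longrightarrow \mathbb A:=S/t^mS$$
*are smooth Artin stacks of finite type.*

We also use the local index theorem [Mal]. Let $\nabla$ be a connection on $\kappa((t))^d$. Its kernel and cokernel have the same dimension, which is at most $d$. If $L$ is a lattice with $\nabla L\subset t^{-r}L\,dt$, then the map $L\to t^{-r}L\,dt$ has index $\mathrm{irr}(\nabla)-(r-1)d$. The irregularity is nonnegative, so
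$$\dim\operatorname{coker}(\nabla:L\to t^{-r}L\,dt)\le rd.\tag{3.1.1}$$

### 3.2. Descent

**Lemma 3.2.1.** *The object $\mathcal O_Y$ lies in the thick tensor ideal generated by $q_*\mathcal O_S$. The bundles $V$ are compact generators of $\mathcal R$, so $\mathcal R$ is rigid.*

*Proof.* The t-structure on $\mathcal R$ is left complete, and $\Gamma$ commutes with filtered colimits in $\mathcal R^{\ge0}$. By Theorem 3.1.1(a), $\Gamma$ is therefore continuous. Thus vector bundles are compact.

The fiber of $\mathcal O_Y\to q_*\mathcal O_S$ is $M[-1]$, where $M$ is associated with the representation $\mathcal O(\mathfrak L^+G)/k$. Each $M^{\otimes n}$ is a sequential colimit of vector bundles. The Milnor sequence and Theorem 3.1.1(a) give $\mathrm{Ext}^n(M^{\otimes n},\mathcal O_Y)=0$ for large $n$.

Hence $\mathcal O_Y$ is a retract of the cone of $M^{\otimes n}[-n]\to\mathcal O_Y$. This cone is a finite extension of the objects $q_*\mathcal O_S\otimes M^{\otimes j}[-j]$, which proves the first assertion.

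Consequently $\mathcal R$ is generated by the image of $q_*$, and so by $q_*\mathcal O_S$. This sheaf is a union of successive extensions of bundles $V$. ∎

### 3.3. Fiberwise criteria

We begin with a standard fact.

**Lemma 3.3.1.** *Let $T$ be a separated classical noetherian scheme of dimension at most $n$. Every $N\in\mathsf{QCoh}(T)^\heartsuit$ is a finite extension of objects $N'[-i]$, where $0\le i\le n$ and $N'$ is a filtered union of finite extensions of residue fields. In particular:*

(a) *A complex whose geometric fibers lie in degrees $[a,b]$ has Tor-amplitude in $[a,b+n]$.*

(b) *Any $\mathsf{QCoh}(T)$-module category is generated by direct images from its geometric fibers.*

*Proof.* Filter $N$ by dimension of support. The subquotients are direct sums of the local cohomology complexes $R\Gamma_z(N_z)$. These lie in degrees $[0,n]$, and their cohomologies are unions of finite length $\mathcal O_{T,z}$-modules.

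For (a), tensor this filtration with the given complex. For (b), take $N=\mathcal O_T$, and note that a field is a direct summand of its algebraic closure. ∎

**Proposition 3.3.2.**

(a) *There is a constant $c_0$ with the following property. If all geometric fibers of $E\in\mathcal R$ lie in degrees $[a,b]$, then $q^*E$ has Tor-amplitude in $[a-c_0,b+c_0]$.*

(b) *Any $\mathcal R$-module category is generated by direct images from its geometric fibers.*

*Proof.* Let $n=\dim\mathbb A$, and let $p$ be a geometric point of $\mathbb A$.

(a) By (3.1.1), the space of first-order deformations of any point of $Y'_p$ has dimension at most $rd$. Slicing a smooth chart, we can therefore cover $Y'_p$ by smooth charts of dimension at most $rd$. By Lemma 3.3.1(a), the restriction of $E$ to $Y'_p$ has Tor-amplitude in $[a,b+rd]$. So does its pullback to $S_p$.

Let $M\in\mathsf{QCoh}(S)^\heartsuit$. Its derived restriction to $S_p$ lies in degrees $[-n,0]$. Thus every geometric fiber of $q^*E\otimes M$ over $\mathbb A$ lies in degrees $[a-n,b+rd]$. Applying Lemma 3.3.1(a) on $\mathbb A$, we see that $c_0=n+rd$ works.

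(b) Passing to the quotient by the submodule in question, we must show that a module $\mathcal V$ with vanishing geometric fibers is zero.

By Lemma 3.3.1(b), $\mathcal V$ vanishes on a smooth affine chart of $Y'_p$. This stack has finite type and affine diagonal, so it is 1-affine ([Ga] §2.2). Hence $\mathcal V$ vanishes on $Y'_p$. Lemma 3.3.1(b) for $\mathbb A$ then shows that $\mathcal V$ vanishes on $Y'$, and so on $S$. Lemma 3.2.1 gives $\mathcal V=0$. ∎

### 3.4. A left adjoint

The next result is a variant of [CR] Proposition 7.2.1. We include the proof because we need its formula.

**Proposition 3.4.1.** *After any base change, pullback along $\pi$ has a left adjoint $\pi_?$. It satisfies base change and the projection formula. Consequently there is an $\mathcal A$-linear adjunction of factorization modules*
$$\pi_?:\mathbf Q(Y)\rightleftarrows\mathbf Q(\mathrm{LS}):\pi^*.$$

*Proof.* Let $T$ be an affine scheme mapping to $\mathfrak g((t))dt$, and put $F=T\times_{\mathrm{LS}}Y$. Over $T\times\mathrm{Gr}_n$, the connection has a pole of order at most some $N_n$ with respect to the universal bundle. Choose the integers $N_n\geq r$ strictly increasing.

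The polar part of the connection is a section of the vector bundle associated with
$$t^{-N_n}\mathfrak g[[t]]dt\,/\,t^{-r}\mathfrak g[[t]]dt.$$
Let $F_n$ be its derived zero locus. Then
$$F=\operatorname{colim}_nF_n.\tag{3.4.1}$$

The map $p_n:F_n\to T$ is a regular embedding followed by a flat projective map, so $p_{n*}$ preserves perfect complexes. Hence $p_n^*$ has a left adjoint, given on perfect complexes by $p_{n?}P=(p_{n*}P^\vee)^\vee$. The left adjoint for $F\to T$ is then
$$M\longmapsto\operatorname{colim}_n\,p_{n?}(M|_{F_n}).\tag{3.4.2}$$

This formula is linear over $T$ and commutes with base change in $T$. Passing to limits proves the first two assertions. All structure functors of $\mathbf Q(-)$ are built from pullbacks and tensor products, so the last assertion follows. ∎

The functors $\pi_s^*$ for $s\ge r$ are jointly conservative, because $\mathfrak g((t))dt=\operatorname{colim}_s S_s$. Equivalently, the images of the functors $\pi_{s?}$ generate $\mathcal A$.

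### 3.5. A uniform bound

Put $c=(r+1)d$.

**Proposition 3.5.1.** *Let $\sigma$ be a geometric point of $\mathrm{LS}$, with fiber $F=\operatorname{colim}F_n$. Then $\dim F_n\le c$ for all $n$. For every vector bundle $V$ on $Y$, the complex $\sigma^*\pi_?V$ lies in degrees $[-c,d+2c]$.*

*Proof.* At a geometric point represented by a connection $\nabla$, the tangent complex of $F$ is
$$\mathfrak g((t))/\mathfrak g[[t]]\xrightarrow{\ \nabla\ }\mathfrak g((t))dt/t^{-r}\mathfrak g[[t]]dt,$$
in degrees $0$ and $1$. The index theorem and the snake lemma give $h^0\le c$ and $h^1\le d$. The Zariski tangent spaces of $F_n$ embed in $H^0$, so $\dim F_n\le c$. The lower bound follows, because $p_{n?}V=\Gamma(F_n,V^\vee)^\vee$.

For the upper bound, embed $\mathrm{Gr}$ in $\operatorname{colim}_N\mathbb P^N$. Enlarge the field, and choose $c+1$ linear forms whose coefficients are algebraically independent over the original field. They have no common zero on any $F_n$. So they define a map $h:F\to\mathbb P^c$ that is finite on each $F_n$.

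Each $F_n$ has bounded structure sheaf and $\mathbb P^c$ is smooth. Hence direct image along $F_n\to\mathbb P^c$ preserves perfect complexes. As in (3.4.2), we obtain a left adjoint $h_?$ compatible with base change.

A geometric fiber of $h$ is a disjoint union of formal moduli problems $\operatorname{colim}_n\operatorname{Spec}A_n$, with each $A_n$ local Artinian. Each has a tangent complex $\mathbb T$ in degrees $0$ and $1$, with $h^1(\mathbb T)\le d+c$. By Koszul duality ([Lu] §2.3), $\operatorname{colim}A_n^\vee$ is the homological Chevalley complex of the Lie algebra $\mathbb T[-1]$. This complex has an exhaustive increasing filtration with associated graded $\mathrm{Sym}(\mathbb T)$. It therefore lies in degrees $[0,d+c]$.

The bundle $V$ is trivial on each of these formal pieces. So all geometric fibers of $h_?V$ lie in degrees $[0,d+c]$. By Lemma 3.3.1(a), $h_?V$ lies in degrees $\le d+2c$. Finally,
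$$\sigma^*\pi_?V=\Gamma(\mathbb P^c,\mathcal O(-c-1)\otimes h_?V)[c],$$
which gives the upper bound. ∎

## 4. An approximation theorem for the vacuum module

In this section we describe functors out of $\mathbf Q(Y)$ as factorization modules. We then prove Theorem 4.6.1, which plays the role that the local acyclicity theorem plays in [CR].

### 4.1. A nonconstant factorization category

Let $\mathcal Y$ be the co-unital factorization space on $X$ with fibers
$$\mathcal Y_{\underline x}=\Gamma(D_{\underline x},\mathfrak g\otimes\Omega^1_X(rx))\,/\,G(D_{\underline x}).$$
Away from $x$, the factorization category $\mathsf{QCoh}(\mathcal Y)$ is $\mathsf{Rep}(G)$. So the two have the same factorization modules at $x$.

Beauville–Laszlo gluing identifies the restriction of $\mathcal Y$ to $X^I_{\mathrm{dR}}\times\{x\}$ with $Y\times_{\mathrm{LS}}\mathrm{LS}_I$. Thus $\mathbf Q(Y)$ is the vacuum module category of $\mathsf{QCoh}(\mathcal Y)$.

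**Lemma 4.1.1.** *The category $\mathsf{QCoh}(\mathcal Y_{X^I})$ is rigid, and vector bundles are compact generators.*

*Proof.* Consider $f:\mathcal Y_{X^I}\to X^I$. Each geometric fiber is a product of copies of $\mathbb BG$ with at most one copy of $Y$.

On bounded-below objects, $f_*$ commutes with restriction to geometric points, since these have finite Tor-dimension over $X^I$. By Theorem 3.1.1(a) and Lemma 3.3.1(a), $f_*$ has finite cohomological dimension. As in Lemma 3.2.1, vector bundles are therefore compact.

The bundles pulled back along the evaluation map $\mathcal Y_{X^I}\to\mathbb BG^I$ generate on each geometric fiber, by Lemma 3.2.1. They generate globally by Lemma 3.3.1(b). ∎

### 4.2. Functors as modules

Let $\mathcal C$ be the commutative factorization category $\mathsf{QCoh}(\mathcal Y\times\mathcal Y)$. Let $B=\Delta_*\mathcal O_{\mathcal Y}$, a commutative factorization algebra in $\mathcal C$. We identify such algebras with commutative algebras in $\mathcal C_{X_{\mathrm{dR}}}$. Away from $x$, the algebra $B$ is the regular representation of $G\times G$.

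Let $\mathrm{Ran}_x$ be the space of finite subsets of $X$ containing $x$. We let $\mathcal R$ act on $\mathcal C|_{\mathrm{Ran}_x}$ through the second factor. For an $\mathcal R$-module $\mathcal D$ and a factorization algebra $A$ in $\mathcal C$, write $A\text{-}\mathsf{mod}^{\mathrm{fact}}(\mathcal D)$ for unital factorization $A$-modules at $x$ in $\mathcal C|_{\mathrm{Ran}_x}\otimes_{\mathcal R}\mathcal D$.

The following is the principle of [CR] §1.4 and [R2] §9.22 in our setting.

**Proposition 4.2.1.** *Passing to kernels gives an equivalence, natural in $\mathcal D$,*
$$\mathrm{Fun}^{\mathrm{fact}}(\mathbf Q(Y),\mathbf Q(Y)\otimes_{\mathcal R}\mathcal D)\simeq B\text{-}\mathsf{mod}^{\mathrm{fact}}(\mathcal D).$$
*For $\mathcal D=\mathcal R$, it takes the identity to $\mathrm{Vac}_B$.*

*Proof.* By Lemma 4.1.1, the terms of $\mathsf{QCoh}(\mathcal Y)$ are self-dual over $X^I_{\mathrm{dR}}$. The unital structure functors preserve vector bundles, so they have linear right adjoints. Hence $\mathsf{QCoh}(\mathcal Y)$ and its vacuum module are self-dual with respect to lax unital functors ([CR] Proposition 3.6.1). The coevaluation is $B$.

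Under this duality, a lax unital family of functors over $\mathrm{Ran}_x$ becomes a lax unital family of kernels $N$. Compatible isomorphisms $H\simeq\mathrm{id}\otimes H$ over the disjoint loci become compatible isomorphisms $N\simeq B\boxtimes N$. These are the data of a factorization $B$-module. By §2.2, allowing lax unital functors changes nothing. ∎

### 4.3. A free resolution

Let $\mathrm{ind}:\mathcal C_X\to\mathcal C_{X_{\mathrm{dR}}}$ be induction of left D-modules. Let $J$ be the corresponding left adjoint on commutative algebras, that is, the functor of jets. Thus $J\,\mathrm{Sym}(E)=\mathrm{Sym}(\mathrm{ind}\,E)$.

Call $E\in\mathcal C_X$ *standard* if it is a finite sum of bundles pulled back from $\mathbb B(G\times G)$ and twisted by line bundles on $X$.

**Lemma 4.3.1.** *There is an augmented commutative algebra $\widetilde B=B\times B'$ that is the geometric realization of augmented algebras $B_n=\mathrm{Sym}(\mathrm{ind}\,E_n)$, with each $E_n$ standard.*

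*Proof.* Choose an embedding $G\subset GL(W)$ and an equivariant projection $\mathrm{pr}:\mathrm{End}(W)\to\mathfrak g$. Put $M=\mathrm{End}(W)^{\oplus2}$, with $G\times G$ acting by
$$(g_1,g_2)\cdot(a,b)=(g_2ag_1^{-1},\,g_1bg_2^{-1}).$$
The map $g\mapsto(g,g^{-1})$ makes $G^+=G\sqcup\{0\}$ an invariant closed subvariety of $M$. We augment $\mathcal O(G^+)$ at $0$.

Choose an equivariant simplicial resolution $Q_\bullet\to\mathcal O(G^+)$ by augmented $\mathcal O(M)$-algebras, with each $Q_n$ the symmetric algebra of a finite-dimensional representation. The usual construction by killing cycles provides one, since the rings are noetherian and $G\times G$ is reductive. Pull these algebras back to $\mathcal C_X$.

Let $(P_1,\nabla_1)$ and $(P_2,\nabla_2)$ be the two universal connections. Let $E$ be the dual of $\mathfrak g_{P_2}\otimes\Omega^1_X(rx)$. The expression $\mathrm{pr}(\nabla(a)b)$ defines a map of augmented algebras
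$$\mathrm{Sym}(\mathrm{ind}\,E)\longrightarrow J\mathcal O(M).$$
Set
$$\widetilde B=J\mathcal O(G^+)\otimes_{\mathrm{Sym}(\mathrm{ind}\,E)}\mathcal O.$$

We have $J\mathcal O(G^+)=J\mathcal O(G)\times\mathcal O$, so $\widetilde B$ is a product. Its first factor classifies isomorphisms $g:P_1\simeq P_2$ on the disk with $\nabla(g)g^{-1}=0$. This factor is $B$.

The bar construction now presents $\widetilde B$ as the realization of
$$B_n=JQ_n\otimes\mathrm{Sym}(\mathrm{ind}\,E)^{\otimes n}.\qquad ∎$$

### 4.4. Chiral modules

Let $A$ be an augmented commutative algebra in $\mathcal C_{X_{\mathrm{dR}}}$, with augmentation ideal $A^+$. Then $A^+[-1]$ is a Lie algebra for the chiral tensor product. Denote by $\mathcal K(A)$ the category of all its modules in $\mathcal C_{\mathrm{Ran}_x}$, with no condition on support. This is the category of modules for a continuous $\mathcal R$-linear monad. Write $i:\{x\}\to\mathrm{Ran}_x$ for the inclusion.

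We use three known facts.

**(K1)** Naturally in $\mathcal D$, the category $A\text{-}\mathsf{mod}^{\mathrm{fact}}(\mathcal D)$ is the full subcategory of $\mathcal K(A)\otimes_{\mathcal R}\mathcal D$ of objects supported at $x$. The underlying object of $\mathrm{Vac}_A$ is $i_*A_x$. This is chiral Koszul duality; see [FG] §7 and [CR] §§3.14, 3.16.

**(K2)** Restriction of scalars identifies modules for a product $A_1\times A_2$ of unital factorization algebras with pairs consisting of an $A_1$-module and an $A_2$-module ([CR] Lemma 3.14.2).

**(K3)** If $A=\mathrm{Sym}(L)$, then $A^+[-1]$ is the chiral envelope of the abelian Lie-$*$ algebra $L[-1]$, and $\mathrm{Vac}_A\in\mathcal K(A)$ is induced from the trivial module. The Chevalley resolution therefore gives $\mathrm{Vac}_A$ an exhaustive increasing filtration whose $n$-th subquotient is free on
$$\mathrm{Sym}^{*,n}(L)\otimes^*i_*\mathcal O.$$
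See [FG] §§6–7 and [CR] §§3.18, 4.7.

In [CR], (K1) and (K2) are stated for modules in an arbitrary factorization category. To obtain the versions with coefficients, apply them to the product of $\mathcal C$ with the direct image of $\mathcal C|_{\mathrm{Ran}_x}\otimes_{\mathcal R}\mathcal D$ to the Ran space. This product is again a factorization category.

From now on, put
$$\mathcal K=\mathcal K(\widetilde B),\qquad \mathbb V=\mathrm{Vac}_{\widetilde B}=\mathrm{Vac}_B\oplus\mathrm{Vac}_{B'}.$$
By Proposition 4.2.1, (K1) and (K2), we may regard any factorization functor $H:\mathbf Q(Y)\to\mathbf Q(Y)\otimes_{\mathcal R}\mathcal D$ as an object of $\mathcal K\otimes_{\mathcal R}\mathcal D$. For $v\in\mathcal D$ we then have
$$\mathrm{Hom}(\mathrm{id}\otimes v,H)=\mathrm{Hom}_{\mathcal K\otimes_{\mathcal R}\mathcal D}(\mathbb V\otimes v,H).\tag{4.4.1}$$

### 4.5. Cells

For $E$ standard and $n\geq0$, let $P(E,n)\in\mathcal K$ be the free module on
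$$(\mathrm{ind}\,E)^{\otimes^*n}\otimes^*i_*\mathcal O.$$
Let $\mathcal K_0$ be the thick subcategory generated by these objects. We write $\underline{\mathrm{Hom}}$ for the inner Hom of $\mathcal K$ with values in $\mathcal R$.

**Lemma 4.5.1.** *The object $P(E,n)$ is compact. Let $H$ be a factorization endofunctor of $\mathbf Q(Y)$. Then $\underline{\mathrm{Hom}}(P(E,n),H)$ is a sequential colimit of finite extensions of objects*
$$V_2\otimes H_x(V_1)[-n],$$
*where $V_1$ and $V_2$ are finite-dimensional representations of $G$.*

*Proof.* Let $u:X^n_{\mathrm{dR}}\to\mathrm{Ran}_x$ be the natural map. The module $P(E,n)$ is free on $u_!\,\mathrm{ind}(E^{\boxtimes n})$. The bundle $E^{\boxtimes n}$ is compact by Lemma 4.1.1 for $G\times G$. The three functors applied to it have continuous right adjoints, so $P(E,n)$ is compact.

Let $N\in\mathsf{QCoh}(Y\times Y)$ be the kernel of $H_x$. The object $u^!i_*N$ is supported at $(x,\dots,x)$. Over the formal neighborhood of this point, the stack is constant with fiber $Y\times Y$. The quasicoherent sheaf underlying $u^!i_*N$ is
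$$N\otimes\big(k((t))/k[[t]]\big)^{\otimes n}[-n].$$
To compute the inner Hom, tensor this with the dual of $E^{\boxtimes n}$ and push forward to the second copy of $Y$. The filtration by pole order gives the stated description. ∎

Call a factorization endofunctor $H$ *coconnective* if $H_x(V)\in\mathcal R^{\ge0}$ for every finite-dimensional representation $V$ of $G$. Call $M\in\mathcal K$ *$p$-connective* if $\mathrm{Hom}(M,H)$ lies in degrees $\ge p$ for every coconnective $H$.

The $p$-connective objects are closed under colimits and extensions. By Lemma 4.5.1, $P(E,n)$ is $n$-connective.

### 4.6. Approximation of the vacuum

Say that $M\in\mathcal K$ is *approximable* if it has the following property. For every $p$, every map $P\to M$ with $P\in\mathcal K_0$ factors as $P\to P'\to M$, where $P'\in\mathcal K_0$ and the cone $M/P'$ is $p$-connective.

**Theorem 4.6.1.** *The object $\mathbb V$ is approximable, and it is the filtered colimit of the objects of $\mathcal K_0$ mapping to it. In particular, $\mathrm{Hom}(\mathbb V,-)$ commutes with filtered colimits of coconnective endofunctors.*

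We will need a lemma.

**Lemma 4.6.2.** *Approximable objects form a stable subcategory containing $\mathcal K_0$. If $M=\operatorname{colim}_jM_j$, with $M_j$ approximable and $M/M_j$ $j$-connective, then $M$ is approximable.*

*Proof.* The last assertion follows from compactness of the objects of $\mathcal K_0$. Closure under shifts is clear.

For cones, let $M$ be the cone of a map $M_1\to M_2$ of approximable objects, and let $P\to M$ be given. Factor $P[-1]\to M_1$ through some $P_1\in\mathcal K_0$ with $M_1/P_1$ $p$-connective. We obtain a map
$$\mathrm{cone}(P[-1]\to P_1)\longrightarrow M_2.$$
Factor this through some $P_2\in\mathcal K_0$ with $M_2/P_2$ $p$-connective.

Then $P\to M$ factors through $P'=\mathrm{cone}(P_1\to P_2)$. The quotient $M/P'$ is the cone of $M_1/P_1\to M_2/P_2$, so it is $p$-connective. ∎

*Proof of Theorem 4.6.1.* Consider pairs consisting of a Lie algebra for the chiral tensor product and a module over it. Geometric realizations of such pairs are computed on underlying objects. So by Lemma 4.3.1, the pair $(\widetilde B^+[-1],\mathbb V)$ is the realization of the pairs $(B_n^+[-1],\mathrm{Vac}_{B_n})$.

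Equivalently, $\mathbb V=|M_\bullet|$, where $M_n\in\mathcal K$ is induced from $\mathrm{Vac}_{B_n}\in\mathcal K(B_n)$.

Induction preserves free modules. By (K3), $M_n$ therefore has an exhaustive filtration whose $m$-th subquotient is a direct summand of $P(E_n,m)$. Hence $M_n$ is $0$-connective, and it is approximable by Lemma 4.6.2.

The skeletal filtration of the underlying semisimplicial object has subquotients $M_n[n]$. Applying Lemma 4.6.2 again shows that $\mathbb V$ is approximable. The same filtrations show that $\mathbb V$ lies in the subcategory generated by $\mathcal K_0$, which gives the colimit presentation.

For the last claim, choose $P'\in\mathcal K_0$ with $\mathbb V/P'$ $p$-connective. On coconnective objects, $\mathrm{Hom}(\mathbb V,-)$ agrees with the continuous functor $\mathrm{Hom}(P',-)$ in degrees less than $p$. ∎

## 5. Factorization functors at a geometric point

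Here we recall Bogdanova's theorem and combine it with Theorem 4.6.1. The result, Proposition 5.2.1, is the pointwise input for §6.

### 5.1. Two fixed local systems

Let $\sigma_1,\sigma_2\in\mathrm{LS}(\kappa)$, with $\kappa$ algebraically closed. Let $Z=\sigma_1\times_{\mathrm{LS}_\kappa}\sigma_2$ be the space of horizontal isomorphisms between them.

**Theorem 5.1.1** (Bogdanova). *The space $Z$ is an affine derived scheme. For every $\kappa$-linear DG category $\mathcal D$, integral transforms along $Z$ define an equivalence*
$$\mathsf{QCoh}(Z)\otimes_\kappa\mathcal D\ \xrightarrow{\ \sim\ }\ \mathrm{Fun}^{\mathrm{fact}}_\kappa(\mathbf Q(\sigma_1),\mathbf Q(\sigma_2)\otimes_\kappa\mathcal D).$$

This is the main theorem of [Bo] over the ground field $\kappa$, applied to the modules $\mathsf{Vect}_{\sigma_1}$ and $\mathsf{Vect}_{\sigma_2}\otimes_\kappa\mathcal D$. The left side is the category of linear functors between those modules, because the components of the stack of local systems with restricted variation are quotients of formal affine schemes by $G$.

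We will meet the right side as a fiber. Let $y_1\in Y(\kappa)$ lift $\sigma_1$, and let $\mathbf M$ be a $\kappa$-linear factorization module. The map $y_1:\operatorname{Spec}\kappa\to Y_\kappa$ is affine. Base change along it is both a limit and a colimit, since it amounts to taking modules over an algebra. So (2.1.1) gives
$$\mathrm{Fun}^{\mathrm{fact}}(\mathbf Q(Y),\mathbf M)\otimes_{\mathsf{QCoh}(Y_\kappa)}\mathsf{Vect}_\kappa\simeq\mathrm{Fun}^{\mathrm{fact}}_\kappa(\mathbf Q(\sigma_1),\mathbf M).\tag{5.1.1}$$
Under this identification, direct image from the fiber is precomposition with $y_1^*$.

### 5.2. Maps out of the vacuum

Let $\Omega=\pi^*\pi_?$, a factorization endofunctor of $\mathbf Q(Y)$. Let $\eta:\mathrm{id}\to\Omega$ be the unit of the adjunction.

**Proposition 5.2.1.** *For every geometric point $y:\operatorname{Spec}\kappa\to Y$, the unit $\eta$ induces an isomorphism*
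$$\kappa\ \xrightarrow{\ \sim\ }\ \mathrm{Hom}_{\mathcal K}(\mathbb V,\Omega\otimes y_*\kappa).$$

*Proof.* Put $\sigma=\pi(y)$. By (4.4.1) and adjunction, the target is
$$\mathrm{Hom}(y^*,\sigma^*\pi_?)=\mathrm{End}(\sigma^*).$$
The element $1\in\kappa$ maps to the identity of $\sigma^*$, which is nonzero. So it suffices to show that the target is one-dimensional.

*Step 1.* Let $F=\operatorname{colim}F_n$ be the fiber of $\pi$ over $\sigma$, with maps $\rho_n:F_n\to Y$. The point $y$ defines a point $e\in F(\kappa)$, and we may assume that $e$ lies in every $F_n$. Write $\kappa_e$ for its skyscraper sheaf.

Define
$$\psi:\mathsf{QCoh}(F_n)\longrightarrow\mathrm{Fun}^{\mathrm{fact}}(\mathbf Q(Y),\mathbf Q(\sigma)),\qquad \psi(N)=p_{n*}(N\otimes\rho_n^*(-)).$$
These functors are $\mathsf{QCoh}(Y_\kappa)$-linear and compatible with direct image along $F_n\to F_{n+1}$. We have $\psi(\kappa_e)=y^*$. By (3.4.2) and Grothendieck duality,
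$$\sigma^*\pi_?=\operatorname{colim}_n\psi(\omega_{F_n}).$$

For $N\in\mathsf{QCoh}(F_n)$, consider the map
$$\operatorname{colim}_m\mathrm{Hom}_{F_m}(\kappa_e,N)\longrightarrow\mathrm{Hom}(\psi(\kappa_e),\psi(N))=\mathrm{Hom}_{\mathcal K}(\mathbb V,y_*\psi(N)).\tag{5.2.1}$$
We claim that it is an isomorphism whenever $N$ is bounded.

*Step 2.* First let $N=z_*\kappa'$ for a geometric point $z$ of $F_n$. Let $y'\in Y(\kappa')$ be its image, and let $u:Z_m\to F_m$ be the base change of $y':\operatorname{Spec}\kappa'\to Y_\kappa$. Then $N=u_*N'$ for a skyscraper sheaf $N'$.

By adjunction and (5.1.1), the map (5.2.1) becomes
$$\operatorname{colim}_m\mathrm{Hom}_{Z_m}(u^*\kappa_e,N')\longrightarrow\mathrm{Hom}(\psi'(u^*\kappa_e),\psi'(N')),$$
where $\psi'$ is the base change of $\psi$ along $y'$.

The colimit of the affine schemes $Z_m$ is the affine scheme $Z$ of Theorem 5.1.1, formed for $\pi(y')$ and $\sigma$ over $\kappa'$. So this ind-system is essentially constant, and the left side is a Hom complex on $Z$. The functor $\psi'$ is the integral transform along $Z$, which is fully faithful by that theorem. This proves the claim for $z_*\kappa'$.

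*Step 3.* Both sides of (5.2.1) commute with filtered colimits in $\mathsf{QCoh}(F_n)^{\ge0}$. For the left side, this holds because $\kappa_e$ is coherent. For the right side, it holds by Theorem 4.6.1, because $y_*\psi(N)$ is coconnective when $N$ is.

Lemma 3.3.1, applied to the classical scheme underlying $F_n$, now reduces the claim to Step 2.

*Step 4.* Each $\omega_{F_n}$ is bounded, and it lies in degrees $\ge-c$ by Proposition 3.5.1. So Theorem 4.6.1 and the claim give
$$\mathrm{Hom}_{\mathcal K}(\mathbb V,\Omega\otimes y_*\kappa)=\operatorname{colim}_n\operatorname{colim}_m\mathrm{Hom}_{F_m}(\kappa_e,\omega_{F_n}).$$
By cofinality of the diagonal, this is $\operatorname{colim}_n\mathrm{Hom}_{F_n}(\kappa_e,\omega_{F_n})=\kappa$. ∎

## 6. Proof of the main theorem

We first treat coefficient categories with bounded poles, and then deduce Theorem 1.1.1 by descent along the maps $\pi_r$.

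### 6.1. The case of bounded poles

For a factorization module $\mathbf M$, put
$$\Psi(\mathbf M)=\mathrm{Fun}^{\mathrm{fact}}(\mathbf Q(\mathrm{LS}),\mathbf M).$$

**Theorem 6.1.1.** *For every $r\geq 1$ and every $\mathcal R_r$-module category $\mathcal D$, the functor*
$$\iota_{\mathcal D}:\mathcal D\longrightarrow\Psi(\mathbf Q(Y_r)\otimes_{\mathcal R_r}\mathcal D),\qquad v\mapsto\pi_r^*(-)\otimes v,$$
*is an equivalence.*

The proof occupies the next three subsections.

### 6.2. A vanishing pro-object

For $P\in\mathcal K_0$ mapping to $\mathbb V$, composing with $\mathbb V\to\mathrm{id}\xrightarrow{\eta}\Omega$ gives a map $P\to\Omega$. Define
$$\mathcal E(P)=\mathrm{cone}\big(\mathcal O_Y\to\underline{\mathrm{Hom}}(P,\Omega)\big)\in\mathcal R.$$
As $P$ varies, these form a pro-object $\mathcal E$ of $\mathcal R$.

**Proposition 6.2.1.** *The pro-object $\mathcal E$ is zero.*

*Proof.* The objects $M\in\mathcal R$ with $\mathcal E\otimes M=0$ form a thick tensor ideal. By Lemma 3.2.1, it is therefore enough to show that $q^*\mathcal E=0$.

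*Step 1: boundedness.* Fix $P$. By Lemma 4.5.1 and Proposition 3.5.1, the geometric fibers of $\mathcal E(P)$ lie in a finite range of degrees that does not depend on the point. By Proposition 3.3.2(a), $q^*\mathcal E(P)$ has finite Tor-amplitude.

By Lemma 4.5.1 and (3.4.2), $q^*\mathcal E(P)$ is also built from perfect complexes using countable colimits. The ring $\mathcal O(S)$ has countable dimension over $k$. Hence the cohomology of $q^*\mathcal E(P)$ has countable dimension as well.

*Step 2: connectivity.* By Theorem 4.6.1, we can factor $P\to P'\to\mathbb V$ with $\mathbb V/P'$ $p$-connective, for $p$ as large as we wish.

Let $y$ be a geometric point of $Y$. Since $P'$ is compact and $\mathcal R$ is rigid, $\underline{\mathrm{Hom}}(P',-)$ is $\mathcal R$-linear. Therefore
$$y^*\mathcal E(P')=\mathrm{cone}\big(\kappa\to\mathrm{Hom}(P',\Omega\otimes y_*\kappa)\big).$$
By Proposition 5.2.1, this equals
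$$\mathrm{Hom}(\mathbb V/P',\Omega\otimes y_*\kappa)[1].$$

By Proposition 3.5.1, the functor $(\Omega\otimes y_*\kappa)[-c]$ is coconnective. So $y^*\mathcal E(P')$ lies in degrees $\ge p-c-1$, for every $y$. By Proposition 3.3.2(a), $q^*\mathcal E(P')$ has Tor-amplitude bounded below by
$$a=p-c-1-c_0.$$

*Step 3: vanishing.* By Step 1, $q^*\mathcal E(P')$ is represented by a bounded-above complex of countably generated free modules. By Step 2, its truncation in degree $a$ is a quasi-isomorphic complex whose lowest term is flat. That term is countably presented, so it has projective dimension at most one [La].

Thus $q^*\mathcal E(P')$ is represented by a bounded complex of projective modules in degrees $\ge a-1$. On the other hand, $q^*\mathcal E(P)$ is bounded above. For $p$ large, the map $q^*\mathcal E(P')\to q^*\mathcal E(P)$ is therefore null. ∎

### 6.3. Full faithfulness

Let $v,w\in\mathcal D$. Precomposition with $\pi^*$ is left adjoint to precomposition with $\pi_?$. By (4.4.1) and Theorem 4.6.1,
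$$\mathrm{Hom}(\iota_{\mathcal D}v,\iota_{\mathcal D}w)=\mathrm{Hom}(\mathbb V\otimes v,\Omega\otimes w)=\lim_P\mathrm{Hom}(P\otimes v,\Omega\otimes w).$$

For compact $P$, the functor $\mathcal R\to\mathcal K$ given by acting on $P$ has the continuous $\mathcal R$-linear right adjoint $\underline{\mathrm{Hom}}(P,-)$. Tensoring this adjunction with $\mathcal D$ gives
$$\mathrm{Hom}(P\otimes v,\Omega\otimes w)=\mathrm{Hom}_{\mathcal D}(v,\underline{\mathrm{Hom}}(P,\Omega)\otimes w).$$

Hence the cone of $\mathrm{Hom}(v,w)\to\mathrm{Hom}(\iota_{\mathcal D}v,\iota_{\mathcal D}w)$ is
$$\lim_P\mathrm{Hom}_{\mathcal D}(v,\mathcal E(P)\otimes w).$$
This vanishes by Proposition 6.2.1, so $\iota_{\mathcal D}$ is fully faithful.

### 6.4. Essential surjectivity

Write $\mathbf M=\mathbf Q(Y_r)\otimes_{\mathcal R_r}\mathcal D$. Since $\iota_{\mathcal D}$ is continuous and fully faithful, it suffices to show that its image contains generators of $\Psi(\mathbf M)$.

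For $s\ge r$, consider the functor
$$\mathcal N_s:=\mathrm{Fun}^{\mathrm{fact}}(\mathbf Q(Y_s),\mathbf M)\longrightarrow\Psi(\mathbf M),\qquad H\mapsto H\circ\pi_s^*.$$
The right adjoints of these functors are given by precomposition with $\pi_{s?}$. They are jointly conservative by §§2.2 and 3.4. So the images of the categories $\mathcal N_s$ generate $\Psi(\mathbf M)$.

Regard $\mathcal D$ as an $\mathcal R_s$-module through the closed embedding $Y_r\to Y_s$. By (2.1.1), this does not change $\mathbf M$. Then $\mathcal N_s$ is a module for $\mathsf{QCoh}(Y_s\times Y_s)$. By Proposition 3.3.2(b) for the group $G\times G$, it is generated by direct images from its geometric fibers.

Let $(y_1,y_2)$ be a $\kappa$-point of $Y_s\times Y_s$, lying over $(\sigma_1,\sigma_2)$. By (2.1.1) and (5.1.1), the fiber of $\mathcal N_s$ at this point is
$$\mathrm{Fun}^{\mathrm{fact}}_\kappa(\mathbf Q(\sigma_1),\mathbf Q(\sigma_2)\otimes_\kappa\mathcal D_{y_2}).$$
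By Theorem 5.1.1, this is generated by the integral transforms with kernels $\mathcal O_Z\otimes v$, for $v\in\mathcal D_{y_2}$.

The two maps from $Z$ to $\mathrm{LS}$ are identified. So composing such a transform with $\sigma_1^*$ gives the functor $\sigma_2^*(-)\otimes\Gamma(Z,\mathcal O_Z)\otimes v$. Its image in $\Psi(\mathbf M)$ is
$$\iota_{\mathcal D}\big(y_{2*}(\Gamma(Z,\mathcal O_Z)\otimes_\kappa v)\big).$$
This completes the proof of Theorem 6.1.1. ∎

### 6.5. Conclusion of the proof

By the definition of $\Phi$, we have
$$\mathrm{Fun}^{\mathrm{fact}}(\Phi\mathcal M_1,\Phi\mathcal M_2)=\mathrm{Fun}_{\mathcal A}(\mathcal M_1,\Psi\Phi\mathcal M_2).$$
So it suffices to show that the unit $\iota:\mathcal M\to\Psi\Phi\mathcal M$ is an equivalence for every $\mathcal A$-module $\mathcal M$.

Put $\mathcal D_r=\mathcal R_r\otimes_{\mathcal A}\mathcal M$. Then
$$\mathbf Q(Y_r)\otimes_{\mathcal A}\mathcal M=\mathbf Q(Y_r)\otimes_{\mathcal R_r}\mathcal D_r,$$
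and we have commutative squares
$$\begin{array}{ccc}
\mathcal M&\xrightarrow{\ \iota\ }&\Psi(\mathbf Q(\mathrm{LS})\otimes_{\mathcal A}\mathcal M)\\[2pt]
{\scriptstyle\pi_r^*}\big\downarrow&&\big\downarrow{\scriptstyle\pi_r^*}\\[2pt]
\mathcal D_r&\xrightarrow{\ \iota_{\mathcal D_r}\ }&\Psi(\mathbf Q(Y_r)\otimes_{\mathcal A}\mathcal M).
\end{array}$$
The lower arrows are equivalences by Theorem 6.1.1.

By Proposition 3.4.1, both vertical arrows have left adjoints $\pi_{r?}$. Base change and the projection formula show that the squares still commute after passing to these left adjoints.

The images of the functors $\pi_{r?}$ generate $\mathcal A$, so they generate $\mathcal M$. Thus the left vertical arrows are jointly conservative. By §2.2, so are the right vertical arrows. Hence the images of the functors $\pi_{r?}$ also generate $\Psi\Phi\mathcal M$.

For $v\in\mathcal D_r$ and $m\in\mathcal M$, we now have
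$$\mathrm{Hom}(\pi_{r?}v,m)=\mathrm{Hom}(v,\pi_r^*m)=\mathrm{Hom}(\iota_{\mathcal D_r}v,\pi_r^*\iota m)=\mathrm{Hom}(\iota\pi_{r?}v,\iota m).$$
So $\iota$ is fully faithful. Its image contains the generators $\pi_{r?}\iota_{\mathcal D_r}v=\iota\pi_{r?}v$, so it is an equivalence. This proves Theorem 1.1.1. ∎
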